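\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ql}{\bar{\mathbb{Q}}_{\ell}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GQ}{\operatorname{G}_{\mathbb{Q}}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[Motivic representations with open image]{Motivic Galois Representations over $\Q$ with Open Image in Every Dimension}
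\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katz constructed motivic representations $\GQ\rightarrow \GL_n(\Z_\ell)$ with open image when $n\geq 6$ is even and $\ell$ is $1$ modulo $3$ or $4$. We construct such representations for every $n$, provided that $\ell\not\equiv 47,143,167 \pmod{168}$. For the remaining $\ell$, we construct them as soon as $n$ reaches the least quadratic non-residue modulo $\ell$. We also obtain, for every $n\geq 3$, infinitely many motivic compatible systems over $\Q$ which have distinct Hodge--Tate weights and monodromy group $\GL_n$ at every prime.
\end{abstract}

\maketitle

\section{Introduction}

Let $\ell$ be a prime and let $\GQ$ be the absolute Galois group of $\Q$. Call an $\ell$-adic representation of $\GQ$ \textit{motivic} if, over $\Ql$, it is a subquotient of $H^i(W_{\bar\Q},\Ql)(r)$ for a smooth projective variety $W/\Q$ and integers $i,r$. Such a representation is finitely ramified and de Rham at $\ell$. The cyclotomic character has open image in $\GL_1(\Z_\ell)$. By a theorem of Serre \cite{SerreAb}, the Tate module of an elliptic curve without complex multiplication has open image in $\GL_2(\Z_\ell)$. We are concerned with the problem of finding motivic representations of $\GQ$ with open image in $\GL_n(\Z_\ell)$ for $n\geq 3$. The difficulty is that such a representation cannot be a twist of its dual.

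If the word ``motivic'' is dropped, much is known. Greenberg \cite{Greenberg} produced representations with open image when $\ell$ is regular and large in terms of $n$, and Maire \cite{Maire} did so for all $n$ and all odd $\ell$. Further results are due to Ray \cite{Ray1,Ray2} and Tang \cite{Tang1,Tang2}. These constructions do not yield motivic representations in $\GL_n$ for $n\geq 3$. The geometric lifting theorems of \cite{FKP} do not apply either, since their condition on complex conjugation cannot be met in $\GL_n$ for such $n$.

The motivic problem was taken up by Katz \cite{KatzNote}. Using the cohomology of curves, he solved it when
\begin{enumerate}
\item $n$ is even and at least $6$, and
\item $\ell\equiv 1 \pmod 3$ or $\ell\equiv 1\pmod 4$.
\end{enumerate}
His representations have only two Hodge--Tate weights. In dimension three, van Geemen and Top \cite{vGT} had earlier found non-self-dual motivic representations of $\GQ$ with distinct weights. Closely related is the use of middle convolution by Dettweiler and Reiter \cite{DR} to realize general linear groups over a finite field as Galois groups over $\Q(t)$, in dimensions which are large in terms of the field.

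We treat every dimension, at the cost of using varieties of higher dimension. Let $k$ be an imaginary quadratic field of discriminant $-D$, and set
\[
n(D):=\begin{cases}\max\{3,\ \varphi(D)/2\}&\text{if $D$ is odd,}\\
\max\{3,\ \varphi(D)/2+1\}&\text{if $D$ is even.}\end{cases}
\]
Thus $n(D)=3$ for $D=3,4,7,8$. By a \textit{compatible system with coefficients in $k$} we mean a family of representations $\rho_\lambda:\GQ\rightarrow\GL_n(\Ql)$, indexed by all primes $\ell$ and embeddings $\lambda:k\hookrightarrow\Ql$, with the following property. There are polynomials $P_p\in k[z]$ such that, for each $\lambda$ and almost all $p$, the representation $\rho_\lambda$ is unramified at $p$ and Frobenius has characteristic polynomial $\lambda(P_p)$.

\begin{Th}\label{main}
Let $n\geq n(D)$. There are infinitely many $n$-dimensional compatible systems $(\rho_\lambda)$ of representations of $\GQ$ with coefficients in $k$, no two of which differ by a character twist, such that the following hold for every $\lambda:k\hookrightarrow \Ql$.
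\begin{enumerate}
\item\label{m1} The representation $\rho_\lambda$ is motivic.
\item\label{m2} Its image is Zariski dense in $\GL_n$.
\item\label{m3} If $\ell$ splits in $k$, its image is conjugate to an open subgroup of $\GL_n(\Z_\ell)$.
\item\label{m4} If $D\in\{3,4,8\}$, or if $(D,n)=(7,3)$, its Hodge--Tate weights are $n$ consecutive integers.
\end{enumerate}
\end{Th}

In particular, for every $n$ and every $\ell$ there is a motivic representation $\GQ\rightarrow\GL_n(\Ql)$ with Zariski dense image and distinct Hodge--Tate weights. For representations with coefficients in $\Z_\ell$ we obtain the following.

\begin{Cor}\label{cor}
There is a motivic representation $\GQ\rightarrow \GL_n(\Z_\ell)$ with open image in each of the following cases:
\begin{enumerate}
\item\label{c1} $n\geq 1$ is arbitrary and $\ell\not\equiv 47,143,167\pmod{168}$;
\item\label{c2} $\ell$ is any odd prime and $n$ is at least the least quadratic non-residue modulo $\ell$.
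\end{enumerate}
If $\ell$ is odd and $\ell\not\equiv 23\pmod{24}$, the representation may be taken to have distinct Hodge--Tate weights.
\end{Cor}

The corollary does not cover every pair $(n,\ell)$. For fixed $n$, the primes left out lie in a set of density at most $\min\{1/16,\,2^{-1-\pi(n)}\}$, where $\pi(n)$ is the number of primes up to $n$. For fixed $\ell$, the dimensions left out are $O(\ell^{1/6})$ by the bound of Burgess \cite{Burgess}. The least prime for which Theorem \ref{main} leaves a case open is $\ell=47$, and that case is $n=3$.

The proof uses hypergeometric local systems, and it relies on the results of Levelt, Beukers--Heckman \cite{BH}, Katz \cite{ESDE} and Fedorov \cite{Fedorov} recalled in section \ref{prelim}. As in \cite{KatzNote}, we specialize a family with large monodromy. The device of placing branch points at conjugate imaginary points is familiar from inverse Galois theory \cite{MM}. The main point here is that a hypergeometric local system whose parameters at infinity are the \textit{negatives} of its parameters at zero can descend to $\Q$, after a quadratic twist, without being self-dual.

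\section{Notation}\label{notation}
\begin{itemize}
\item Fix $\bar\Q\subset\C$. Let $\delta:=\sqrt{-D}\in k$ and $E:=\Q(\mu_D)$, so that $k\subseteq E$.
\item Let $\chi:\GQ\rightarrow(\Z/D)^\times$ be the cyclotomic character. Let $\varepsilon$ be the primitive quadratic character modulo $D$ attached to $k$. We write $\varepsilon(\sigma)$ for $\varepsilon(\chi(\sigma))$. Note that $\varepsilon(-1)=-1$.
\item Set $H:=\ker\varepsilon\subset(\Z/D)^\times$ and $h:=\#H=\varphi(D)/2$. Thus $H=\op{Gal}(E/k)$.
\item Fix $n\geq n(D)$. Let $J$ be the disjoint union of $H$ and a set $J_0$ with $n-h$ elements. The group $H$ acts on $J$, by multiplication on $H$ and trivially on $J_0$.
\item Define $a_j\in\Z/D$ by $a_j:=j$ for $j\in H$ and $a_j:=0$ for $j\in J_0$. Then $a_{uj}=ua_j$ for $u\in H$.
\item Set $\alpha_j:=\exp(2\pi i a_j/D)$, and let $\alpha$ be the multiset $\{\alpha_j\}_{j\in J}$. Operations such as $-\alpha$, $s\alpha$ and $\alpha^{-1}$ are performed elementwise.
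\item Varieties are not required to be geometrically connected. Frobenius means geometric Frobenius.
\end{itemize}

\section{The General Strategy}\label{strategy}

We shall construct lisse sheaves of rank $n$ on an open subset $U$ of $\mathbb{P}^1_\Q$ whose geometric monodromy groups contain $\SL_n$. We then choose a rational point of $U$ at which the monodromy does not drop for one prime, and show that it drops for no prime. This section contains the three general lemmas needed for these last steps. The first is Serre's form of Hilbert's irreducibility theorem.

\begin{Lemma}\label{hilbert}
Let $U\subseteq \mathbb{P}^1_\Q$ be a dense open subset and let $\pi_1(U)\rightarrow \Pi$ be a continuous surjection onto a compact $\ell$-adic Lie group. For infinitely many $b\in U(\Q)$, the specialization $\GQ\rightarrow\Pi$ at $b$ is surjective.
\end{Lemma}
\begin{proof}
The Frattini subgroup $\Phi$ of $\Pi$ is open \cite[\S 10.6]{SerreMW}. Apply Hilbert's irreducibility theorem to the connected cover of $U$ with group $\Pi/\Phi$.
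\end{proof}

\begin{Lemma}\label{motivic}
Let $V$ be a variety over $\Q$. Every irreducible subquotient of $H^i_c(V_{\bar\Q},\Ql)$ is motivic.
\end{Lemma}
\begin{proof}
We use induction on $\dim V$. By resolution of singularities, some dense open subset $V^\circ$ of $V$ is also a dense open subset of a smooth projective variety $W$. The excision sequences for $V^\circ\subseteq V$ and $V^\circ\subseteq W$ show that the given subquotient occurs in the compactly supported cohomology of $W$, of $V\setminus V^\circ$ or of $W\setminus V^\circ$. The last two have smaller dimension.
\end{proof}

The next argument is modelled on Serre's proof that the rank and the component group of the monodromy group of a compatible system do not depend on the prime.

\begin{Lemma}\label{allprimes}
Let $(\rho_\lambda)$ be a compatible system of representations of $\GQ$ with coefficients in $k$, all of whose irreducible subquotients are motivic. If one member $\rho_{\lambda_0}$ has Zariski dense image in $\GL_n$, then so does every member.
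\end{Lemma}
\begin{proof}
Let $G$ be the Zariski closure of the image of the semisimplification of $\rho_\lambda$. Let $C$ be a connected component of $G$, and let $\Omega\subseteq\GQ$ be its preimage, which is a coset of an open normal subgroup. Since $\GL_n$ is connected, $\rho_{\lambda_0}(\Omega)$ is Zariski dense in $\GL_n$. By the Chebotarev density theorem, the polynomials $P_p$ for which $p$ has a Frobenius element in $\Omega$ are therefore Zariski dense in the space of monic polynomials of degree $n$. This remains true if finitely many $p$ are discarded. Zariski density of a set of $k$-points is unaffected by extension of scalars. Hence the characteristic polynomial map is dominant on every component $C$ of $G$.

It follows first that the reductive group $G^\circ$ has rank $n$. Thus, up to conjugacy, $G^\circ=\GL_{n_1}\times\dots\times\GL_{n_s}$ with $\sum n_i=n$. Each component $C$ permutes the $s$ blocks. If this permutation had a cycle of length $e>1$, every element of $C$ would have two eigenvalues whose ratio is a primitive $e$-th root of unity. This contradicts dominance, so $G=G^\circ$.

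The determinants of the blocks are now $s$ Hodge--Tate characters of $\GQ$ whose joint image is Zariski dense in $\mathbb{G}_m^s$. Each is the product of an integral power of the $\ell$-adic cyclotomic character and a character of finite order \cite[Chapter III]{SerreAb}. Therefore $s=1$. In particular $\rho_\lambda$ is irreducible and equals its semisimplification.
\end{proof}

\section{Preliminaries on Hypergeometric Local Systems}\label{prelim}

Let $\beta=\{\beta_1,\dots,\beta_n\}$ and $\gamma=\{\gamma_1,\dots,\gamma_n\}$ be multisets of complex roots of unity with $\beta_i\neq\gamma_j$ for all $i,j$. The fundamental group of $\C\setminus\{0,1\}$ is freely generated by two positively oriented loops, a small circle about $0$ and a large circle enclosing $0$ and $1$. By a theorem of Levelt, there is a unique local system $\cH(\beta,\gamma)$ of rank $n$ for which the monodromy matrices $A$ and $B$ along these loops satisfy
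\begin{equation}\label{levelt}
\begin{gathered}
\det(z-A)=\prod_j(z-\beta_j),\qquad \det(z-B)=\prod_j(z-\gamma_j),\\
\op{rank}(A-B)=1.
\end{gathered}
\end{equation}
It is irreducible; see \cite[Proposition 3.3 and Theorem 3.5]{BH}. Set $\Gamma:=\langle A,B\rangle$. We use three known results.

The first is the cohomological form of Euler's integral formula. It is obtained from \cite[Theorem 5.3.1]{ESDE} by the Riemann--Hilbert correspondence.

\begin{Th}[Katz]\label{convolution}
Extend each of the rank one local systems $\cH(\beta_j,\gamma_j)$ by zero to $\C^\times$, and let $m:(\C^\times)^n\rightarrow\C^\times$ be the product map. On $\C\setminus\{0,1\}$, the sheaf
\[R^im_!\big(\cH(\beta_1,\gamma_1)\boxtimes\dots\boxtimes\cH(\beta_n,\gamma_n)\big)\]
is isomorphic to $\cH(\beta,\gamma)$ for $i=n-1$, and is zero otherwise.
\end{Th}

\begin{Th}[Beukers--Heckman {\cite[Theorems 5.3, 5.8 and 6.5]{BH}}]\label{BHth}
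\leavevmode
\begin{enumerate}
\item If $\Gamma$ is imprimitive, then $\beta$ or $\gamma$ is stable under multiplication by some root of unity other than $1$.
\item Suppose that $\Gamma$ is primitive and has infinite image in $\op{PGL}_n(\C)$. Suppose also that there is no $d\in\C^\times$ for which $d\beta$ and $d\gamma$ are both stable under inversion. Then the Zariski closure of $\Gamma$ contains $\SL_n$.
\end{enumerate}
\end{Th}

\begin{Th}[Fedorov {\cite[Theorem 1]{Fedorov}}]\label{hodge}
Write $\beta_j=\exp(2\pi i v_j)$ and $\gamma_j=\exp(2\pi i w_j)$, where
\[0\leq v_1\leq\dots\leq v_n<1\quad\text{and}\quad 0\leq w_1\leq\dots\leq w_n<1.\]
The local system $\cH(\beta,\gamma)$ underlies a polarizable complex variation of Hodge structure, which is unique up to a shift of the grading. Up to such a shift, the jumps of its Hodge filtration, with multiplicity, are the integers
\[\#\{i\mid v_i<w_j\}-j,\qquad j=1,\dots,n.\]
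\end{Th}

Conventions in the literature differ by passage to the dual local system. This has no effect on any of the properties for which we use these theorems.

\section{The Monodromy Group}\label{monodromy}

We apply the above with $\beta=\alpha$ and $\gamma=-\alpha$.

\begin{Lemma}\label{disjoint}
The multisets $\alpha$ and $-\alpha$ have no element in common.
\end{Lemma}
\begin{proof}
If $D$ is odd, the elements of $\alpha$ have odd order and those of $-\alpha$ have even order. Suppose that $D$ is even, so that $4\mid D$. We must show that $a_i\neq a_j+D/2$ for all $i,j$. Elements of $H$ are odd and $D/2$ is even and non-zero in $\Z/D$. Hence only the case $i,j\in H$ needs attention, and then $a_j+D/2=(1+D/2)a_j$. The element $1+D/2$ generates the kernel of the reduction map from $(\Z/D)^\times$ to $(\Z/\frac{D}{2})^\times$. As $\varepsilon$ is primitive, $\varepsilon(1+D/2)=-1$. Thus $a_j+D/2\notin H$.
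\end{proof}

The local system $\cH:=\cH(\alpha,-\alpha)$ is therefore defined.

\begin{Prop}\label{SLn}
The Zariski closure of the monodromy group $\Gamma$ of $\cH$ has identity component $\SL_n$.
\end{Prop}
\begin{proof}
The evaluation of the quadratic Gauss sum gives
\begin{equation}\label{tau}
\tau:=\op{tr}A=\sum_{j\in J}\alpha_j=n-h+\frac{\mu(D)+i\sqrt D}{2},
\end{equation}
where $\mu$ is the M\"obius function. Thus $\tau$ lies in $k$ and is not real. Moreover $|\tau|>1$. Indeed, if $D>4$, the imaginary part of $\tau$ exceeds $1$. If $D\in\{3,4\}$, then $h=1$ and the real part is at least $3/2$. We verify the three hypotheses in part (2) of Theorem \ref{BHth}.

If $s\alpha=\alpha$, then $s\tau=\tau$ and so $s=1$. The same applies to $-\alpha$. By part (1) of Theorem \ref{BHth}, the group $\Gamma$ is primitive.

Suppose that $\Gamma$ has finite image in $\op{PGL}_n(\C)$. Since $\det\Gamma$ is finite, $\Gamma$ is then finite, and we may assume that $A$ and $B$ are unitary. The matrix $A-B$ has rank one and operator norm at most $2$, so its trace has absolute value at most $2$. But $\op{tr}(A-B)=2\tau$, a contradiction.

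Finally, suppose that $d\alpha$ is stable under inversion. Then $\alpha^{-1}=s\alpha$ with $s=d^2$. The number $s$ is a root of unity, and on summing we find that $s=\bar\tau/\tau$. Hence $s\in k$ and $s\neq 1$. If $n-h\geq2$, then $1$ is the only repeated element of $\alpha$, which forces $s=1$. So $n-h\leq 1$. Then $h\geq 2$ and $D>4$, and therefore $s=-1$. If $D$ is odd, the equality $\alpha^{-1}=-\alpha$ is impossible, by the parity of the orders. If $D$ is even, then $n>h$, so $1$ lies in $\alpha$ and in $\alpha^{-1}=-\alpha$. This contradicts Lemma \ref{disjoint}.

The Zariski closure of $\Gamma$ thus contains $\SL_n$. It has finite determinant, and the assertion follows.
\end{proof}

\section{Descending to $\Q$}\label{descent}

For $\sigma\in\GQ$, set
\[\theta(\sigma):=\varepsilon(\sigma)\chi(\sigma)^{-1}\in(\Z/D)^\times.\]
Because $\varepsilon(-1)=-1$, the homomorphism $\theta$ takes values in $H$. Let $\bT$ be the $n$-dimensional torus over $\Q$ whose character group has basis $\{x_j\}_{j\in J}$, with Galois action
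\begin{equation}\label{action}
\sigma(x_j)=x_{\theta(\sigma)j}^{\varepsilon(\sigma)}.
\end{equation}
The character $t:=\prod_j x_j$ satisfies $\sigma(t)=t^{\varepsilon(\sigma)}$. It defines a smooth homomorphism $m:\bT\rightarrow T$, where $T$ is the norm one torus of $k/\Q$. Set $U:=T\setminus\{1\}$. Since $T$ is an open subset of a conic with a rational point, $U$ is isomorphic to an open subset of $\mathbb{P}^1_\Q$. The coordinate $t$ identifies $U(\C)$ with $\C\setminus\{0,1\}$.

For $u\in H$, the rule $[u]^*x_j=x_{uj}$ commutes with \eqref{action}. It defines an automorphism $[u]$ of $\bT$ over $\Q$ such that $m\circ[u]=m$.

\begin{Lemma}\label{kummer}
There is a homomorphism $\kappa:\pi_1(\bT)\rightarrow\Z/D$ with the following properties.
\begin{enumerate}
\item Over $\bar\Q$, it defines the Kummer cover obtained by extracting a $D$-th root of $\prod_j x_j^{a_j}$, where $\mu_D$ is identified with $\Z/D$ by means of $\exp(2\pi i/D)$.
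\item For $u\in H$, one has $[u]^*\kappa=u^{-1}\kappa$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Write the character group $X^*(\bT)$ additively. Kummer theory gives a Galois equivariant isomorphism $H^1(\bT_{\bar\Q},\mu_D)\simeq X^*(\bT)/D$. The element $a:=\sum_j a_jx_j$ satisfies
\[\sigma(a)=\varepsilon(\sigma)\sum_j a_jx_{\theta(\sigma)j}=\varepsilon(\sigma)\theta(\sigma)^{-1}a=\chi(\sigma)a.\]
Hence the corresponding class in
\[H^1(\bT_{\bar\Q},\Z/D)=H^1(\bT_{\bar\Q},\mu_D)\otimes\op{Hom}(\mu_D,\Z/D)\]
is Galois invariant. The identity of $\bT$ gives a decomposition $\pi_1(\bT)=\pi_1(\bT_{\bar\Q})\rtimes\GQ$. The invariant class extends uniquely to a homomorphism $\kappa$ which is trivial on $\GQ$. Since $[u]$ fixes the identity and $[u]^*a=u^{-1}a$, part (2) follows from this uniqueness.
\end{proof}

\begin{Lemma}\label{function}
The rational function
\[g:=\delta^{\,n-1}\,\frac{\prod_{j\in J}(1-x_j)}{1-t}\]
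on $\bT$ is defined over $\Q$ and is fixed by $[u]$ for all $u\in H$.
\end{Lemma}
\begin{proof}
The function $g$ is symmetric in the $x_j$. It is therefore fixed by each $[u]$, and by each $\sigma$ with $\varepsilon(\sigma)=1$. If $\varepsilon(\sigma)=-1$, then
\[\sigma(g)=(-\delta)^{n-1}\frac{\prod_j(1-x_j^{-1})}{1-t^{-1}}
=(-\delta)^{n-1}\frac{(-1)^n\,t^{-1}\prod_j(1-x_j)}{-t^{-1}(1-t)}=g.\qedhere\]
\end{proof}

Let $X\subset\bT$ be the open subset on which $t\neq1$ and $x_j\neq 1$ for all $j$. It is defined over $\Q$, and $g$ is a unit on it. Let $Y\rightarrow X$ be the fibre product of the cover defined by $\kappa$ and the cover $y^2=g$. This is a torsor under the constant group $\Delta:=\Z/D\times\Z/2$, and $Y\rightarrow U$ is smooth of relative dimension $n-1$.

Let $\psi:\Z/D\rightarrow E^\times$ be the character with $\psi(1)=\exp(2\pi i/D)$. For an embedding $\lambda:E\hookrightarrow\Ql$, let $\cL_\lambda$ be the rank one sheaf on $X$ defined by $\lambda\circ\psi\circ\kappa$. Let $\cQ$ be the rank one sheaf of order two defined by $y^2=g$. Writing $m$ also for the map $X\rightarrow U$, we set
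\[\cF_\lambda:=R^{n-1}m_!(\cL_\lambda\otimes\cQ).\]
This is a sheaf on the curve $U$ over $\Q$. By proper base change, its stalk at $b\in U(\Q)$ is a $\Delta$-eigenspace in $H^{n-1}_c(Y_{b,\bar\Q},\Ql)$.

For each $\lambda$, choose an isomorphism $\iota:\Ql\simeq\C$ such that $\iota\circ\lambda$ is the inclusion $E\subset\C$. Let $\mathcal{S}$ be the rank one local system on $\C\setminus\{0,1\}$ defined by $\sqrt{1-t}$.

\begin{Prop}\label{sheaf}
The following assertions hold.
\begin{enumerate}
\item\label{s1} The sheaf $\cF_\lambda$ is lisse of rank $n$, and the complex local system attached to it by $\iota$ is $\cH\otimes\mathcal{S}$. The sheaves $R^im_!(\cL_\lambda\otimes\cQ)$ vanish for $i\neq n-1$.
\item\label{s2} The geometric monodromy group of $\cF_\lambda$ has identity component $\SL_n$.
\item\label{s3} Up to isomorphism, $\cF_\lambda$ depends only on the restriction of $\lambda$ to $k$.
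\item\label{s4} If $\ell$ splits in $k$, the representation of $\pi_1(U)$ on $\cF_\lambda$ is conjugate to one with values in $\GL_n(\Z_\ell)$.
\end{enumerate}
\end{Prop}
\begin{proof}
Over $\C$, the sheaf $\cL_\lambda$ is the external product of the rank one local systems on $\C^\times$ with monodromy $\alpha_j$. The formula for $g$ shows that $\cQ$ is $\mathcal{S}^{\boxtimes n}\otimes m^*\mathcal{S}$. The local system $\mathcal{S}$ has monodromy $1$ along the small circle and $-1$ along the large one. Therefore
\[\cL_\lambda\otimes\cQ\simeq\Big(\mathop{\boxtimes}_{j\in J}\cH(\alpha_j,-\alpha_j)\Big)\otimes m^*\mathcal{S}\quad\text{on }X(\C).\]
Part \eqref{s1} follows from the projection formula, Theorem \ref{convolution} and the comparison of \'etale and singular cohomology.

The monodromy group of $\cH\otimes\mathcal{S}$ is generated by $A$ and $-B$. It shares a subgroup of finite index with $\Gamma$. Thus part \eqref{s2} follows from Proposition \ref{SLn}.

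Two embeddings of $E$ which agree on $k$ differ by an element $u\in H$, which replaces $\psi$ by $\psi^u$. By Lemmas \ref{kummer} and \ref{function}, the automorphism $[u^{-1}]$ of $X$ over $U$ preserves $\cQ$ and pulls back $\psi\circ\kappa$ to $\psi^u\circ\kappa$. This proves part \eqref{s3}.

Suppose that $\ell$ splits in $k$. Every automorphism of $\Ql$ over $\Q_\ell$ then fixes $\lambda(k)$. By part \eqref{s3}, the character of $\pi_1(U)$ on $\cF_\lambda$ takes values in $\Q_\ell$. Since the representation is absolutely irreducible, the $\Q_\ell$-span of its image is a central simple $\Q_\ell$-algebra of degree $n$. The rank of every element of this algebra is divisible by its index. The algebra contains an element corresponding to $A+(-B)$, which has rank one by \eqref{levelt}. It is therefore split, and the representation is defined over $\Q_\ell$. Its image is compact and so preserves a lattice. This proves part \eqref{s4}.
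\end{proof}

\begin{Prop}\label{compatible}
For $b\in U(\Q)$, the stalks $\cF_{\lambda,b}$ form a compatible system with coefficients in $k$.
\end{Prop}
\begin{proof}
Spread out the torsor $Y_b\rightarrow X_b$ over $\Z[1/N]$ for some $N$. Fix $\lambda$. By generic base change, for almost all $p$ the groups $H^i_c(X_{b,\bar\Q},\cL_\lambda\otimes\cQ)$ are unramified at $p$ and agree with the cohomology of the fibre at $p$. They vanish for $i\neq n-1$. By the trace formula, the $e$-th power of Frobenius at $p$ acts on $\cF_{\lambda,b}$ with trace
\[(-1)^{n-1}\,\lambda\Big(\sum_{x\in X_b(\mathbb{F}_{p^e})}\psi\big(\kappa(\op{Frob}_x)\big)\,\eta\big(g(x)\big)\Big),\]
where $\eta$ is the quadratic character of $\mathbb{F}_{p^e}^\times$. The inner sum is an element of $E$ which does not depend on $\lambda$. It lies in $k$ by part \eqref{s3} of Proposition \ref{sheaf}. Newton's identities now give the polynomials $P_p$.
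\end{proof}

\begin{Prop}\label{regular}
Suppose that $D\in\{3,4,8\}$ or $(D,n)=(7,3)$. There is a dense open subset $U^\circ\subseteq U$ such that, for all $b\in U^\circ(\Q)$ and all $\lambda$, the Hodge--Tate weights of $\cF_{\lambda,b}$ are $n$ consecutive integers.
\end{Prop}
\begin{proof}
By resolution of singularities and generic smoothness, there is a dense open subset $U^\circ$ over which $Y$ is the complement of a relative simple normal crossings divisor in a smooth projective family. Over $U^\circ(\C)$, the groups $H^{n-1}_c(Y_b(\C),\Q)$ form a variation of mixed Hodge structure whose weight graded pieces are polarizable. The group $\Delta$ acts on it. The eigenspace which corresponds to $\cF_\lambda$ under $\iota$ is the irreducible local system $\cH\otimes\mathcal{S}$. It therefore has a single weight, and is a polarizable complex variation of Hodge structure. Twisting by $\mathcal{S}$ does not change Hodge numbers. On an irreducible local system such a variation is unique up to a shift, so its Hodge numbers are those of Theorem \ref{hodge}.

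For $D=3,4,8$, the group $H$ is $\{1\}$, $\{1\}$, $\{1,3\}$ respectively. Thus all $v_j$ lie in $[0,\frac12)$ and $w_j=v_j+\frac12$. The jumps are $n-j$ for $j=1,\dots,n$. For $(D,n)=(7,3)$ we have
\[(v_j)=\tfrac1{14}(2,4,8),\qquad (w_j)=\tfrac1{14}(1,9,11),\]
and the jumps are $-1,1,0$. In all cases they are $n$ consecutive integers.

Let $b\in U^\circ(\Q)$. The de Rham comparison theorem holds for the cohomology of $Y_b$, functorially in the variety \cite{Beilinson}. Since $Y_b$ is smooth, it holds for compactly supported cohomology by Poincar\'e duality. The action of $\Delta$ is defined over $\Q$. Hence, up to the choice of sign, the Hodge--Tate weights of $\cF_{\lambda,b}$ are the jumps of the Hodge filtration on the corresponding eigenspace in $H^{n-1}_{\mathrm{dR},c}(Y_b/\Q)\otimes_\Q\Ql$. The isomorphism $\iota$ identifies this filtered space with the eigenspace considered above.
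\end{proof}

\section{Proof of the Main Theorem}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U^\circ$ be as in Proposition \ref{regular} when that proposition applies, and set $U^\circ:=U$ otherwise. Fix one embedding $\lambda_0$. There is at most one integer $r$ for which the Tate twist $\cF_{\lambda_0}(r)$ has determinant of finite order. Choose any other $r$. By part \eqref{s2} of Proposition \ref{sheaf}, the image of $\pi_1(U^\circ)$ on $\cF_{\lambda_0}(r)$ is Zariski dense in $\GL_n$. This sheaf is defined over a completion of $E$, so the image is a compact Lie group to which Lemma \ref{hilbert} applies. We obtain $b\in U^\circ(\Q)$ at which the specialization has the same image. Set
\[\rho_\lambda:=\cF_{\lambda,b}(r).\]

By Proposition \ref{compatible}, this is a compatible system with coefficients in $k$. By Lemma \ref{motivic}, the irreducible subquotients of its members are motivic. Lemma \ref{allprimes} now gives part \eqref{m2}. In particular each $\rho_\lambda$ is irreducible, and part \eqref{m1} follows. Part \eqref{m4} is Proposition \ref{regular}.

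Suppose that $\ell$ splits in $k$. By part \eqref{s4} of Proposition \ref{sheaf}, we may assume that the image of $\rho_\lambda$ is a closed subgroup $\Pi$ of $\GL_n(\Z_\ell)$. Its Lie algebra is stable under conjugation by $\Pi$, and hence by $\GL_n$. It is therefore an ideal of $\mathfrak{gl}_n(\Q_\ell)$. Since $\Pi$ has infinite image in $\op{PGL}_n$, this ideal does not consist of scalars. Since $\det\Pi$ is infinite, it is not contained in $\mathfrak{sl}_n$. It is thus all of $\mathfrak{gl}_n(\Q_\ell)$, and $\Pi$ is open. This proves part \eqref{m3}.

Finally, suppose that finitely many such systems have been found, and let $\rho'$ be the direct sum of their members at $\lambda_0$. View $\rho'$ as a representation of $\pi_1(U^\circ)$ which is trivial on the geometric fundamental group. Choose $b$ by applying Lemma \ref{hilbert} to $\cF_{\lambda_0}(r)\oplus\rho'$. The geometric monodromy of $\cF_{\lambda_0}$ is not scalar. Hence there is $\sigma\in\GQ$ such that $\rho'(\sigma)=1$ and $\rho_{\lambda_0}(\sigma)$ is not scalar. The new system is not a twist of any of the earlier ones.
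\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $n\leq2$, use the cyclotomic character and an elliptic curve without complex multiplication. Let $n\geq 3$.

An odd prime $\ell\not\equiv23\pmod{24}$ is congruent to $1$ modulo $3$, to $1$ modulo $4$ or to $3$ modulo $8$. It splits in the field with $D=3$, $4$ or $8$ respectively. Parts \eqref{m3} and \eqref{m4} of Theorem \ref{main} give the last assertion. A prime which is congruent to $1$, $2$ or $4$ modulo $7$ splits in $\Q(\sqrt{-7})$, and this includes $\ell=2$. The primes which remain are those congruent to $23$ modulo $24$ and to $3$, $5$ or $6$ modulo $7$. These are the classes $143$, $47$ and $167$ modulo $168$. This proves part \eqref{c1}.

For part \eqref{c2}, we may assume that $\ell\equiv3\pmod4$. The least non-residue $q$ modulo $\ell$ is a prime. Since $-q$ is a residue, $\ell$ splits in $\Q(\sqrt{-q})$. Here $D$ equals $8$, $q$ or $4q$, according as $q=2$, $q\equiv3\pmod4$ or $q\equiv1\pmod4$. In each case $n(D)\leq\max\{3,q\}\leq n$, and Theorem \ref{main} applies.
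\end{proof}

\section{Examples}\label{examples}

The matrices $A$ and $B$ of \eqref{levelt} may be taken to be the companion matrices of $f(z):=\prod_j(z-\alpha_j)$ and $(-1)^nf(-z)$. The four families which exist for all $n\geq3$ are listed below, with $\omega:=\frac{-1+\sqrt{-3}}2$ and $\nu:=\frac{-1+\sqrt{-7}}2$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c}
$D$ & $f(z)$ & open image in $\GL_n(\Z_\ell)$ for\\
\hline
$3$ & $(z-1)^{n-1}(z-\omega)$ & $\ell\equiv1\pmod3$\\
$4$ & $(z-1)^{n-1}(z-i)$ & $\ell\equiv1\pmod4$\\
$7$ & $(z-1)^{n-3}(z^3-\nu z^2+\bar\nu z-1)$ & $\ell\equiv1,2,4\pmod7$\\
$8$ & $(z-1)^{n-2}(z^2-\sqrt{-2}\,z-1)$ & $\ell\equiv1,3\pmod8$
\end{tabular}
\end{center}

For $D\in\{3,4\}$, the group $H$ is trivial and $\bT=T^n$. The $D$-torsion of $T$ consists of rational points, and the cover $\kappa$ is the $D$-th power map on the first factor. Thus $Y_b$ is the variety of points $(w,x_2,\dots,x_n,y)\in T^n\times\mathbb{G}_m$ such that
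\[w^Dx_2\cdots x_n=b,\qquad y^2=\delta^{\,n-1}\,\frac{(1-w^D)(1-x_2)\cdots(1-x_n)}{1-b}.\]

\begin{Remark}\leavevmode
\begin{enumerate}
\item The table covers every prime $\ell<47$, including $2$ and $3$. The prime $47$ splits in $\Q(\sqrt{-15})$, and $n(15)=4$. Thus for $\ell=47$ only $n=3$ is missing.
\item The splitting condition in part \eqref{m3} of Theorem \ref{main} cannot be removed from the construction. By \eqref{tau}, the trace of $A$ generates $k$. If $\ell$ does not split in $k$, the sheaf $\cF_\lambda$ is therefore not defined over $\Q_\ell$.
\end{enumerate}
\end{Remark}

\end{document}
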